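# Almost Disjoint Families Without Refinements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Call a set *positive* for a maximal almost disjoint family if finitely many members of the family do not almost cover it. Is there always an almost disjoint family with a member inside each positive set? This is Hechler's question whether every nowhere dense subset of $\omega^*$ is a $\mathfrak c$-set. We show, relative to infinitely many supercompact cardinals, that the answer is independent of ZFC. In our model $\mathfrak c=\aleph_{\omega+1}$, and the answer is negative for every maximal family contained in an $F_\sigma$ ideal. Each such family has a restriction of size $\aleph_1$, so none is completely separable, and the associated nowhere dense sets are not even 2-sets.

Leathrum [Le] asked what makes a maximal almost disjoint family survive forcing, and how many sets it takes to complete a given almost disjoint family. His example was the family of branches of ${}^{<\omega}\omega$, completed by off-branch sets or by antichains. The comparisons with $\mathfrak d$ which motivated him have since been made [Br, Sh1, PG]. This paper concerns an older, local form of the counting question: can a maximal family be chosen to have many members on *every* positive set? Consistently, a family of branches and antichains cannot, and neither can any other family inside an $F_\sigma$ ideal. The proof goes through the question of survival. It produces restrictions of size $\aleph_1$ and keeps them maximal through a long iteration.

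## 1 Basic Notions

Ideals are proper and contain the finite sets, ultrafilters on $\omega$ are nonprincipal, and maximal almost disjoint (MAD) families are infinite.

**1.1 Definition.** Let $\mathcal A$ be a MAD family. An *almost disjoint refinement* for $\mathcal A$ is an almost disjoint family with a member inside each $\mathcal A$-positive set. If $\mathcal A$ is itself such a family, it is *completely separable*. A subset of $\omega^*=\beta\omega\setminus\omega$ is a *$\kappa$-set* if it lies in the closure of each of $\kappa$ pairwise disjoint open sets.

Hechler [He] asked whether every nowhere dense subset of $\omega^*$ is a $\mathfrak c$-set. This holds if and only if every MAD family has an almost disjoint refinement, a statement known as RPC [BS, HS]. Erdős and Shelah [ES] asked whether a completely separable MAD family exists.

RPC follows from each of $\mathfrak a=\mathfrak c$, $\mathfrak b=\mathfrak d$ and $\mathfrak d\le\mathfrak a$ (see [Si2]). The strongest positive results come from Shelah's construction of completely separable families inside a given dense set [Sh2]. It works if $\mathfrak c<\aleph_\omega$, if there is no inner model with a measurable cardinal, or, by [MRS], if $\mathfrak s\le\mathfrak a$. So a counterexample needs large cardinals, and the value of $\mathfrak c$ below is the least possible.

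**1.2 Theorem.** *If GCH is consistent with infinitely many supercompact cardinals, then it is consistent that $\mathfrak c=\aleph_{\omega+1}$ and the following holds.*

*Let $\mathcal J$ be an $F_\sigma$ ideal, let $\mathcal A\subseteq\mathcal J$ be almost disjoint, and let $\mathcal D$ be a family of subsets of members of $\mathcal A$. Suppose that every set outside $\mathcal J$ has infinite intersection with a member of $\mathcal D$. Then there are $X\subseteq\omega$ and sets $D_j\in\mathcal D$ $(j<\omega_1)$, contained in distinct members of $\mathcal A$, such that the sets $D_j\cap X$ form a MAD family on $X$.*

The model is a finite support iteration, itself added by a preparatory forcing. Maximality on $X$ is preserved by means of endomorphisms of the Boolean algebra (§§3–4). Given $\mathcal D$, we build an auxiliary iteration in which many members of $\mathcal D$ converge to an ultrafilter (§§5–6). We cut it at a point where approachability fails, keep isomorphic copies of small parts of it (§7), and add $X$ over these copies (§8).

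The use of $\omega_1$ levels comes from the matrix iterations of Blass and Shelah [BlS]. The ladders of §2 are of the kind used by Hajnal, Juhász and Shelah [HJS], and §5 uses the standard minimal point argument of topological dynamics.

## 2 The Ground Model

Let $\mu=\aleph_\omega$ and $\lambda=\mu^+$. A set is *small* if its size is less than $\mu$. The large cardinals are used only through the following theorem of Jakob and Levine.

**2.1 Fact** [JL]. *Assume GCH and that there are infinitely many supercompact cardinals. In some forcing extension GCH holds and, for every enumeration $\langle x_\beta:\beta<\lambda\rangle$ of the small subsets of $\lambda$, stationarily many $\delta$ of cofinality $\omega_2$ are not approachable. That is, no cofinal subset of $\delta$ of type $\omega_2$ has all its proper initial segments in $\{x_\beta:\beta<\delta\}$.*

**2.2 Lemma.** *In a further extension GCH holds, and each $\beta<\lambda$ is an increasing union of small sets $S_{\beta,n}$ $(n<\omega)$ such that:*

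1. *For each small $x\subseteq\lambda$, the set $\{\beta:\exists n\ x\subseteq S_{\beta,n}\}$ is a nonempty final segment of $\lambda$. Its least element is written $\operatorname{rk}x$.*
2. *For $Z\subseteq\lambda$ put $\Gamma(Z)=\{\operatorname{rk}x:x\subseteq Z\text{ countable}\}$. If $Z$ is countable, so is $\Gamma(Z)$.*
3. *Every club in $\lambda$ contains a set $L$ of type $\omega_1$ which has finite intersection with every set of rank less than $\sup L$.*

*Proof.* Start in the model $V_0$ of 2.1, with $x_\beta\subseteq\beta$. Write $\beta$ as an increasing union of sets $T_n$ with $|T_n|\le\aleph_n$ and $x_\beta\subseteq T_n$ for large $n$. Put $S_{\beta,n}=T_n\cup\bigcup_{\alpha\in T_n}S_{\alpha,n}$. Then $\alpha\in S_{\beta,n}$ implies $S_{\alpha,n}\subseteq S_{\beta,n}$, and (1) holds.

Let $\theta=\omega_2^{V_0}$. For club many $\delta$, all sets of rank below $\delta$ are enumerated before $\delta$. So each club contains an increasing sequence $\langle\gamma_i:i<\theta\rangle$ whose *pattern* $s_{j,n}=\{i:\gamma_i\in S_{\gamma_j,n}\}$ satisfies:

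$(\dagger)$ No unbounded subset of $\theta$ has each proper initial segment inside some $s_{j,n}$.

There are only $2^\theta<\lambda$ patterns, so one such pattern occurs in every club. Fix it, and collapse $\omega_1$ with finite conditions. Each unbounded subset of $\theta$ contains an old one, so $(\dagger)$ persists. Now force with pairs $(F,s)$, where $F\subseteq\theta$ is finite and $s$ is some $s_{j,n}$. An extension enlarges both coordinates and adds no point of $s$ to $F$.

This forcing is ccc. Otherwise there is an antichain of conditions $(F\cup F_\alpha,s_{j_\alpha,n})$, $\alpha<\theta$, in which $F_\beta$ is nonempty and lies above $F_\alpha$ and $j_\alpha$ whenever $\alpha<\beta$. We may assume that a single $k\ge n$ has $\min F_\alpha\in s_{i,k}$ for all $\alpha$ and all other $i\in F_\alpha$. For $\alpha<\beta$, incompatibility means that $F_\alpha$ meets $s_{j_\beta,n}$. Then $\min F_\alpha\in s_{j_\beta,k}$, contrary to $(\dagger)$.

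The generic set is unbounded and meets each $s_{j,n}$ finitely. The whole forcing has size $\theta$ and the $\theta$-cc, so GCH, (1) and (3) hold in the extension.

For (2), cover $Z$ by $y\in V_0$ of size $\aleph_1^{V_0}$, and let $\beta<\beta'$ belong to $\Gamma(Z)$. Some $y\cap S_{\beta',n}$ has rank $\beta'$. In $V_0$, choose a point of it outside each $S_{\beta,k}$. This gives a member of $([y]^{\le\omega})^{V_0}$ with rank in $(\beta,\beta']$. That family is now countable, so $\Gamma(Z)$ is countable. ∎

From now on $V$ is this model, and all elementary submodels contain $\langle S_{\beta,n}\rangle$. Note that $\operatorname{rk}\{\xi\}=\xi+1$ and $\Gamma(Z\cup Z')=\Gamma(Z)\cup\Gamma(Z')$. If $M$ is elementary and $M\cap\lambda=\gamma$, then a small $x\subseteq\lambda$ belongs to $M$ exactly when $\operatorname{rk}x<\gamma$.

## 3 Schemes and Programs

A *retraction* onto a subalgebra is a Boolean homomorphism, not necessarily complete, which is the identity on that subalgebra. Sikorski's extension theorem is used freely.

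**3.1 Definition.** A *scheme* of length $\alpha\le\lambda$ consists of the following.

1. Complete Boolean algebras $\mathbb B_\xi$ $(\xi\le\alpha)$, each a complete subalgebra of the later ones, with $\mathbb B_0=\{0,1\}$. For $\xi<\lambda$, $\mathbb B_\xi$ has a dense set of size at most $\mu$. At limits, the union of the earlier algebras is dense.
2. For $\xi<\alpha$, a $\mathbb B_{\xi+1}$-name $\dot m_\xi$ for a member of $2^\omega$, and retractions $\rho_{\xi,s}:\mathbb B_{\xi+1}\to\mathbb B_\xi$ $(s\in2^{<\omega})$. Each $b\in\mathbb B_{\xi+1}$ must force that $\rho_{\xi,\dot m_\xi\restriction l}(b)\in\dot G$ for almost all $l$.
3. For $\eta\le\alpha$ of cofinality $\omega$, an increasing cofinal sequence $\langle\eta_n\rangle$ and retractions $\rho_{\eta,n}:\mathbb B_\eta\to\mathbb B_{\eta_n}$.
4. A name $\dot{\mathcal U}$ for an ultrafilter on $\omega$ extending a fixed ultrafilter of $V$.

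An *extension* of a scheme keeps the data (1)–(3) and enlarges $\dot{\mathcal U}$. A *trivial step* has $\mathbb B_{\xi+1}=\mathbb B_\xi$ and $\dot m_\xi=0$.

By (2) each step is $\sigma$-centered, so $\mathbb B=\mathbb B_\alpha$ is ccc. Put $\lim_n b_n=[\![\{n:b_n\in\dot G\}\in\dot{\mathcal U}]\!]$. For $b\in\mathbb B_{\xi+1}$ and $b\in\mathbb B_\eta$ respectively,
$$b=\lim_l\bigvee_{|s|=l}\big([\![s\subseteq\dot m_\xi]\!]\wedge\rho_{\xi,s}b\big),\qquad b=\lim_n\rho_{\eta,n}b .$$

Expand $b$ by these identities, always at the first stage where the element appears, until $0$ or $1$ is reached. The result is a countable well-founded *term*, which determines $b$. The indices $\xi$ of the reals $\dot m_\xi$ in it form the *support*, $\operatorname{supp}b$. Unless otherwise specified, a *name* is a sequence of values $[\![k\in\dot C]\!]$, $k<\omega$, and its support is the union of theirs.

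Let $\mathbb B[Z]=\{b:\operatorname{supp}b\subseteq Z\}$. By CH, this has size at most $\aleph_1$ if $Z$ does. Call $Z$ *full* if $\mathbb B[Z]$ is a complete subalgebra, is closed under $\lim$, and contains the values $[\![s\subseteq\dot m_\xi]\!]$ for $\xi\in Z\cap\alpha$. If $N$ is a countably closed elementary submodel containing the scheme, then $N\cap\lambda$ is full and $\mathbb B[N\cap\lambda]=\mathbb B\cap N$.

**3.2 Definition.** A *valuation* is a map $v:\alpha\to\alpha\cup2^{<\omega}$. *Programs* are the finite expressions generated by the following rules. Each program $u$ defines an endomorphism $b\mapsto b^u$ of $\mathbb B$.

- The empty program defines the identity.
- If $u,u'$ are programs, so is $uu'$, and $b^{uu'}=(b^u)^{u'}$.
- If $u$ is a program, $\beta\le\alpha$ and $v$ is a valuation, then $w=(u,\beta,v)$ is a program. It agrees with $u$ on $\mathbb B_\beta$ and is defined above $\beta$ by recursion. For $b\in\mathbb B_{\xi+1}$,
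$$b^w=\begin{cases}(\rho_{\xi,v(\xi)}b)^w&\text{if }v(\xi)\in2^{<\omega},\\ \lim_l\bigvee_{|s|=l}\big([\![s\subseteq\dot m_{v(\xi)}]\!]\wedge(\rho_{\xi,s}b)^w\big)&\text{otherwise.}\end{cases}$$
For $b\in\mathbb B_\eta$ with $\operatorname{cf}\eta=\omega$, put $b^w=\lim_n(\rho_{\eta,n}b)^w$.

A valuation $v$ is identified with the program $(\emptyset,0,v)$. Programs always belong to $V$. They pass to extensions of the scheme, with valuations extended by the identity, and their action on the old algebra does not change.

Programs act on names coordinatewise, and $C^u$ denotes the value of $\dot C^u$ in $V[G]$. If $b$ forces an inclusion between finite Boolean combinations of names and $b^u\in G$, then the same inclusion holds between their $u$-images.

**3.3 Lemma.**

(a) *If all valuations in $u$ are the identity on $\operatorname{supp}b$, then $b^u=b$. For a single valuation, $b^v$ depends only on $v\restriction\operatorname{supp}b$.*

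(b) *Let $Z$ be full. If the valuations in $u$ map $Z$ into $Z\cup2^{<\omega}$, then $u$ maps $\mathbb B[Z]$ into itself, and their values outside $Z$ do not affect its action there. A valuation with all values in $Z\cup2^{<\omega}$ maps $\mathbb B$ into $\mathbb B[Z]$.*

(c) *If $b\in G$ and $\beta\le\alpha$, there are $b'\in G\cap\mathbb B_\beta$ and a finite partial map $\sigma:[\beta,\alpha)\to2^{<\omega}$ such that $b^{(u,\beta,v)}\ge b'^u$ for all $u$ and all $v\supseteq\sigma$.*

(d) *For countable $x$, let $T_x(c)$ be the set of all $v\restriction x$ such that $c^v=1$, where $v$ takes its values in $2^{<\omega}$ and all but finitely many of them are empty. If $\operatorname{supp}a\cap\operatorname{supp}c\subseteq x$, then $a\wedge c\ne0$ if and only if $T_x(a)\cap T_x(c)\ne\emptyset$. Moreover,*
$$c_x=\neg\bigvee\{a:T_x(a)\cap T_x(c)=\emptyset\}$$
*lies above $c$, and is disjoint from every such $a$ which is disjoint from $c$.*

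*Proof.* Parts (a) and (b) follow by induction on programs and terms.

For (c), descend through the stages, staying in $G$. At $\xi+1$, choose $s$ with $\rho_{\xi,s}b\in G$ and set $\sigma(\xi)=s$. At a limit, pass to a smaller element from an earlier stage. This reaches $\mathbb B_\beta$ in finitely many steps.

By (c) with $\beta=0$, $a\wedge c\ne0$ always implies $T_x(a)\cap T_x(c)\ne\emptyset$. Under the assumption on supports, the converse follows from (a) by splicing the two valuations. Both statements about $c_x$ follow. ∎

**3.4 Lemma.** *Let $\alpha<\lambda$, and let $\dot{\mathcal F}$ be a filter containing the cofinite sets and generated by at most $\mu$ names. The scheme can be extended by Mathias forcing for $\dot{\mathcal F}$, adding a set $\dot m_\alpha$. Write*
$$[s,\dot C]=[\![s\subseteq\dot m_\alpha\text{ and }\dot m_\alpha\setminus|s|\subseteq\dot C]\!],\qquad \hat u=(u,\alpha,\mathrm{id}).$$
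*Suppose that $b$ forces $\dot C\in\dot{\mathcal F}$, and that a nonzero $d\le b\wedge b^u$ forces $\dot C^u\in\dot{\mathcal F}$, where $b,d,u$ belong to the old scheme. Then $c=b\wedge[s,\dot C]$ satisfies $d\wedge c\wedge c^{\hat u}\ne0$.*

*Proof.* The conditions with stem $t$ are centered. Extend them to an ultrafilter on the quotient algebra, and let $\rho_{\alpha,t}$ give the Boolean value of membership in it. For $t\supseteq s$ we have $\rho_{\alpha,t}c\ge b\wedge[\![t\setminus|s|\subseteq\dot C]\!]$, where strings are read as characteristic functions. This gives 3.1(2), and also $c^{\hat u}\ge b^u\wedge[s,\dot C^u]$. Finally, $d\wedge[s,\dot C\cap\dot C^u]\neq0$. ∎

## 4 Plans

A plan records, for each level $j<\omega_1$, which substitutions a program may make and what it has to achieve.

**4.1 Definition.** A *plan* $\mathbf p$ is a scheme of limit length $\alpha$ with the following additional data. A small set is *known* if its rank is below $\alpha$. An element or a name is known if its support is.

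*Alphabets.* For $\gamma<\alpha$, $a(\gamma)$ is a set of at most $\aleph_1$ pairs $(j,h)$, where $h$ is a partial map from $\lambda$ to $\lambda$, and the $j$ are bounded in $\omega_1$. For $Z\subseteq\lambda$, let $a_j(Z)$ be the set of $h$ such that $(j',h)\in a(\gamma)$ for some $j'\ge j$ and $\gamma\in\Gamma(Z)\cap\alpha$. Call $Z$, or a name with support $Z$, *$j$-low* if $a_j(Z)=\emptyset$.

A program *respects $Z$ at level $j$* if, whenever one of its valuations $v$ moves some $\xi\in Z$, there is $h\in a_j(Z)$ such that $v(\xi)=h(\xi)$ or $v(\xi)\in2^{<\omega}$.

*Promises.* For $j<\omega_1$, $\Pi_j$ is a set of triples $(\dot X,\dot B,\mathcal B)$. Here $\dot X$ and each member of $\mathcal B$ is a known $j$-low name, and the *middle name* $\dot B$ is known and $(j+1)$-low. In $V[G]$, a program $u$ *keeps* this promise if $X$ is almost covered by $B^u$ and finitely many members of $\mathcal B$.

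The following must be forced for every $j$.

$(*)_j$ Given $b\in G$, finitely many sets $Z\subseteq\lambda$ from $V$, and finitely many promises in $\Pi_j$, some program $u$ has $b^u\in G$, respects these sets at level $j$, and keeps these promises.

By 2.2(2), every name is $j$-low for all large $j$. A program which respects the support of a $j$-low name at level $j$ fixes that name. If $\Pi_j=\emptyset$, then the empty program witnesses $(*)_j$.

**4.2 Definition.** A plan $\mathbf q$ *extends $\mathbf p$ from level $i$* if its scheme extends that of $\mathbf p$ and, for all $j\ge i$, it retains the promises of level $j$ and leaves the pairs $(j,h)$ in the old alphabets unchanged. Write $\mathbf q\le\mathbf p$ if this holds for some $i$. Let $\mathbb K$ be the set of plans in $H(\lambda^+)$ of length less than $\lambda$, with this order.

Call $\mathbf q$ an *$i$-extension* of $\mathbf p$ if it extends $\mathbf p$ from level $0$, makes no new promises below level $i$, and has $(j,\emptyset)\in a(\gamma)$ for all $j<i$ and all new $\gamma$.

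A set $Z$ is *closed* if it is full and closed under the maps in $a_0(Z)$. A plan is *rich* if its known elements are dense and every known set of size at most $\aleph_1$ lies in a known closed set of size at most $\aleph_1$.

A program which respects a closed set $Z$ maps $\mathbb B[Z]$ into itself. For known $Z$, neither closedness nor $\mathbb B[Z]$ changes in a $0$-extension.

**4.3 Lemma.**

(a) *A chain of $0$-extensions, of increasing lengths at most $\lambda$, has a direct limit which is a plan. It is rich if the terms are rich.*

(b) *If $\mathbf q$ extends $\mathbf p$ from level $i$, then $\mathbf p$ has an $i$-extension which differs from $\mathbf q$ only at levels below $i$.*

(c) *Every member of $\mathbb K$ has a rich $i$-extension in $\mathbb K$.*

*Proof.* (a) Take the union of the alphabets and promises, and choose the remaining data arbitrarily. After $b$ is shrunk, each instance of $(*)_j$ is an instance for a term of the chain.

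(b) Below level $i$, restore the alphabets and promises of $\mathbf p$, and add the pairs $(j,\emptyset)$ at the new stages. To check $(*)_j$ for $j<i$, apply 3.3(c) with $\beta$ the length of $\mathbf p$. Take $u$ from $(*)_j$ in $\mathbf p$ for $b'$, and let $v$ be $\sigma$ extended by the identity. If $v$ moves $\xi\in Z$, then $\xi+1\in\Gamma(Z)$ is a new stage, so $v$ respects $Z$. Thus $(u,\beta,v)$ works.

(c) Take an elementary $M\ni\mathbf p$ with $M\cap\lambda\in\lambda$. Add trivial steps up to $M\cap\lambda$, with alphabets $\{(j,\emptyset):j<i\}$. The required closed sets are the sets $N\cap\lambda$, for countably closed elementary $N\in M$ of size $\aleph_1$ containing $\mathbf p$. ∎

By (a) and (b), any $\mu$ dense open subsets of $\mathbb K$ can be met by a chain of $0$-extensions. So $\mathbb K$ adds no sequences of length $\mu$. It adds a scheme of length $\lambda$, and **the final model** is the extension by the algebra of this scheme. Every real in it has a name over a member of the generic filter on $\mathbb K$. By 3.4 for the cofinite filter, Cohen reals are added cofinally often, so $\mathfrak c=\lambda$.

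The next lemma explains the promises.

**4.4 Lemma.** *Suppose that, for all large $j$, the plan $\mathbf q\in\mathbb K$ has the promise $(\dot X,\dot B_j,\{\dot B_{j'}:j'<j\})$ at level $j$. Then $\mathbf q$ forces that every infinite subset of $X$ in the final model has infinite intersection with some $B_j$.*

*Proof.* Let $\dot Y$ be a name over some $\mathbf q'\le\mathbf q$ whose value is a subset of $X$ almost disjoint from all $B_j$. Choose $j$ so large that $\dot Y$ is $j$-low and $\mathbf q'$ has the $j$th promise. Let $b\in G$ force $\dot Y\cap\dot B_j\subseteq n$. By $(*)_j$, some $u$ with $b^u\in G$ fixes $\dot Y$ and keeps the promise. Then $Y\cap B_j^u\subseteq n$, so $Y$ is almost covered by finitely many $B_{j'}$. Hence $Y$ is finite. ∎

## 5 Stable Ultrafilters

Fix names $\dot{\mathcal J},\dot{\mathcal A},\dot{\mathcal D}$, forced to satisfy the hypotheses of 1.2 in the final model, and fix any member of $\mathbb K$. The task is to find an extension which forces the conclusion.

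Write $\mathcal J$ as a union of closed hereditary families $\mathcal K_n$, coded by their finite members. Extend the plan so that the code has a known name, which is $i_0$-low for some $i_0$. Delete all pairs and promises of level below $i_0$, so that the code becomes $0$-low. Let $\mathbf p^*$ be a rich $0$-extension of the result. In this section all plans are $0$-extensions of $\mathbf p^*$.

**5.1 Definition.** A filter $\mathcal F$ in $V[G]$ is *stable at level $j$* if $(*)_j$ holds with the extra demand $C^u\in\mathcal F$, for any given name $\dot C$ with $C\in\mathcal F$.

A *position* is a pair $(\mathbf p,\dot U)$, where $\mathbf p\in\mathbb K$ is rich and $U$ is forced to be an ultrafilter on the algebra of values of known names. It must be disjoint from $\mathcal J$ and generate a filter stable at every level. Extension of positions requires $U$ to increase.

The limit of a chain of fewer than $\lambda$ positions under $0$-extension is a position, as in 4.3(a).

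Work in $V[G]$. Let $\mathcal N_j$ be the space of ultrafilters on the set of programs which contain all sets $\{u:b^u\in G\}$ for $b\in G$, and all sets $\{u:u\text{ respects }Z\text{ at level }j\}$ for $Z\in V$. For $\mathcal E\in\mathcal N_j$ and $W\in\omega^*$, put
$$\mathcal EW=\{C:\ C^u\in W\text{ for }\mathcal E\text{-almost all }u\}.$$
This does not depend on the names chosen, and it is an ultrafilter. If $W$ is disjoint from $\mathcal J$, so is $\mathcal EW$, because $C\in\mathcal K_n$ implies $C^u\in\mathcal K_n$ almost always.

Define $\mathcal E\mathcal E'$ by concatenation, with the $\mathcal E$-quantifier outermost. The $\mathcal N_j$ form a decreasing sequence of compact monoids. Also $(\mathcal E\mathcal E')W=\mathcal E(\mathcal E'W)$, and each orbit $\mathcal N_jW$ is compact, since $\mathcal E\mapsto\mathcal EW$ is continuous.

**5.2 Lemma.** *For all $W$ and $i$, some member of $\mathcal N_iW$ is stable at all levels $j\ge i$.*

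*Proof.* By $(*)_j$, choose $\mathcal P_j\in\mathcal N_j$ which keeps each promise in $\Pi_j$ almost always. For $i\le j\le\omega_1$, recursively put
$$K_j=\mathcal N_iW\cap\bigcap_{i\le j'<j}\mathcal N_{j'+1}\mathcal P_{j'}W_{j'},$$
and for $j<\omega_1$ choose $W_j$ in a minimal nonempty compact $\mathcal N_j$-invariant subset of $K_j$. The sets $K_j$ are compact and $\mathcal N_j$-invariant. They are nonempty because $\mathcal N_{j+1}\mathcal P_jW_j\subseteq K_j$.

Take $W^*\in K_{\omega_1}$ and fix $j\ge i$. Then $W^*=\mathcal E\mathcal P_jW_j$ for some $\mathcal E\in\mathcal N_{j+1}$. By minimality, $W_j=\mathcal E'W^*$ for some $\mathcal E'\in\mathcal N_j$. So $W^*=\mathcal E\mathcal P_j\mathcal E'W^*$.

Given an instance of stability, choose $u,u',u''$ successively from sets in these three ultrafilters, so that the given sets are respected, $b^{uu'u''}\in G$, and $C^{uu'u''}\in W^*$. We can arrange in addition that $u$ fixes the middle names of the given promises, which are $(j+1)$-low, and that $u'$ keeps the promises. Some $d\in G$ forces the finitely many inclusions which witness this. Choose $u''$ with $d^{u''}\in G$, fixing the $j$-low names in these inclusions. Then $uu'u''$ keeps the promises. ∎

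In a rich plan, stability passes to the restriction to known names, since $u$ can be required to respect a known closed set containing $\operatorname{supp}\dot C$. So there is a position on $\mathbf p^*$.

The next lemma extends a position and many other ultrafilters together, so that each new decision depends on only $\aleph_1$ old ones.

**5.3 Lemma.** *Let $(\mathbf p,\dot U)$ be a position. Let $\mathbf q\in\mathbb K$ be a rich $i$-extension of $\mathbf p$, with an $i$-low name $\dot B$ for an infinite pseudo-intersection of $U$. In the extension by the algebra of $\mathbf q$ there is a map $W\mapsto W^+$, from ultrafilters on the known sets of $\mathbf p$ to ultrafilters on those of $\mathbf q$, such that:*

1. *$(\mathbf q,\dot U^+)$ is a position and $U\subseteq U^+$.*
2. *$W^+$ agrees with $W$ on the $i$-low known names of $\mathbf p$.*
3. *For each known name $\dot C$ of $\mathbf q$ there is a set in $V$ of at most $\aleph_1$ known names of $\mathbf p$, such that the restriction of $W$ to these decides whether $C\in W^+$. If $\dot C$ is supported in a known closed set $Z$ of $\mathbf p$, they can be taken supported in $Z$.*

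*Proof.* Consider the valuations which are the identity on a known closed set of $\mathbf p$ and take values in $2^{<\omega}$ elsewhere. By 3.3(b), they send every name to a known name of $\mathbf p$.

Given $b\in G$ and a known set $x$ of $\mathbf p$ of size at most $\aleph_1$, one of these valuations is the identity on $x$ and has $b^v\in G$. To see this, apply 3.3(c) at the length of $\mathbf p$, shrink $b'$ to a known element, and take a closed set containing $x\cup\operatorname{supp}b'$. Let $\mathcal H$ be an ultrafilter on these valuations which meets each such demand almost always. The formula for $\mathcal EW$ defines an ultrafilter $\mathcal HW\supseteq W$ on $\omega$.

By 5.2, choose $\mathcal E\in\mathcal N_i$ such that $\mathcal E\mathcal HU$ is stable at all levels $j\geq i$. Let $W^+$ be the restriction of $\mathcal E\mathcal HW$ to the known sets of $\mathbf q$. Clause (2) is immediate.

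For (3), take a closed $Z\supseteq\operatorname{supp}\dot C$ of size at most $\aleph_1$. Almost always $\dot C^u$ is one of the $\aleph_1$ names supported in $Z$, and each of these has at most $\aleph_1$ images under valuations, by 3.3(a). If $Z$ is known in $\mathbf p$, these names are fixed $\mathcal H$-almost always.

If $C\in U$, then almost always $\dot C^u$ is known in $\mathbf p$ and $B\subseteq^*C^u$. So $C^u\in U$, and hence $C\in U^+$. As before, $U^+$ is disjoint from $\mathcal J$.

It remains to prove stability at a level $j<i$, where all promises belong to $\mathbf p$. We may assume that $b$ and $\dot C$ are known in $\mathbf q$. Using $\mathcal E$, choose $u$ with $b^u\in G$ and $C^u\in\mathcal HU$ which respects the given sets and fixes the middle names. We can also arrange that $z=\operatorname{supp}b^u\cup\operatorname{supp}\dot C^u$ is known in $\mathbf q$.

Using $\mathcal H$, choose $v$ with $b^{uv}\in G$ and $C^{uv}\in U$. Require it to be the identity on the supports of the middle names, and on each $z\cap Z$ which is known in $\mathbf p$, where $Z$ is one of the given sets. Reset $v$ to the identity outside $z$. For each remaining $Z$, the rank of $z\cap Z$ is a new stage, so $v$ respects $Z$ at level $j$.

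Finally, apply the stability of $U$ to $b^{uv}$ and $\dot C^{uv}$, obtaining $u'$. The program $uvu'$ is as required. ∎

## 6 A Convergent Sequence

**6.1 Definition.** An *$i$-response* to a position $(\mathbf p,\dot U)$ is a rich $i$-extension $\mathbf q\in\mathbb K$ of $\mathbf p$ with known names $\dot A,\dot D,\dot B$, where $\dot B$ is $i$-low. It must force that $B\subseteq D\subseteq A$, that $D\in\mathcal D$ and $A\in\mathcal A$, and that $B$ is an infinite pseudo-intersection of $U$.

**6.2 Lemma.** *There are $i<\omega_1$ and a position such that every position which is an $i$-extension of it has an $i$-response.*

*Proof.* First, every position has an $i$-response for some $i$. Add a Mathias real $m$ for $U$, followed by $\omega$ trivial steps, with empty new alphabets. By stability and 3.4, this gives a plan. Since $U$ is disjoint from $\mathcal J$, genericity gives $m\notin\mathcal J$. So a further extension has known names for some $D\in\mathcal D$ with $D\cap m$ infinite, for $B=D\cap m$, and for some $A\in\mathcal A$ containing $D$. Apply 4.3(b) and (c) with $i$ large enough.

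If the lemma fails, build a continuous chain of positions $\mathbf s_i$ $(i\le\omega_1)$ such that $\mathbf s_{i+1}$ is an $i$-extension of $\mathbf s_i$ with no $i$-response. The last position has an $i$-response for some $i$. All steps after $\mathbf s_{i+1}$ are $i$-extensions, so this is an $i$-response to $\mathbf s_{i+1}$, a contradiction. ∎

**6.3 Lemma.** *There are $i<\omega_1$, a continuous chain $\langle\mathbf p_\gamma:\gamma\le\lambda\rangle$ of rich $0$-extensions of $\mathbf p^*$, and names $\dot U,\dot U^\gamma$ over $\mathbf p_\lambda$ for ultrafilters on $\omega$, such that:*

1. *$\mathbf p_{\gamma+1}$ has known names for sets $B_\gamma\subseteq D_\gamma\subseteq A_\gamma$, and forces that $D_\gamma\in\mathcal D$, that $A_\gamma\in\mathcal A$, and that $A_\gamma$ differs from the earlier $A_{\gamma'}$.*
2. *$\dot B_\gamma$ is $i$-low and is forced to lie in $\dot U^\gamma$.*
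3. *For each name $\dot C$, $[\![\dot C\in\dot U^\gamma]\!]=[\![\dot C\in\dot U]\!]$ for all but at most $\aleph_1$ many $\gamma$.*

*Proof.* Starting from 6.2, build positions $(\mathbf p_\beta,\dot U_\beta)$ of increasing lengths, and ultrafilters $U_\beta^\gamma\ni B_\gamma$ $(\gamma<\beta)$ on the known sets of $\mathbf p_\beta$. When a closed set $Z$ of size at most $\aleph_1$ first becomes known, assign to it a set $\Phi(Z)\in V$ of size at most $\aleph_1$. We maintain that $U_\beta^\gamma$ and $U_\beta$ agree on names supported in $Z$ whenever $\gamma\notin\Phi(Z)$.

Let $\mathbf p_{\beta+1}$ be an $i$-response, and apply the map of 5.3 to $U_\beta$ and to all $U_\beta^\gamma$. Let $U_{\beta+1}^\beta$ be any ultrafilter containing $B_\beta$; it extends $U_\beta$. By 5.3(3), the old sets $\Phi(Z)$ still work. For a newly known $Z$, the same clause gives $\aleph_1$ old closed sets $Z'$ which determine all decisions on $Z$. Put $\Phi(Z)=\{\beta\}\cup\bigcup_{Z'}\Phi(Z')$.

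At a limit $\beta\le\lambda$, let $U_\beta$ be the union of the earlier terms. Let $U_\beta^\gamma$ be the limit of the earlier $U_{\beta'}^\gamma$ along an ultrafilter on $\beta$ containing the final segments.

For $\gamma'<\gamma$, the set $A_{\gamma'}$ is known in $\mathbf p_\gamma$ and lies in $\mathcal J$, so it is not in $U_\gamma$. It is therefore almost disjoint from $B_\gamma$, which gives the last part of (1). ∎

## 7 Isomorphic Copies

Let $\mathfrak T$ code the objects of 6.3, and let $\mathbb B$ be the algebra of $\mathbf p_\lambda$. Fix large regular cardinals $\chi\ll\chi'\ll\chi''$. A *model* is a small, countably closed $N\prec H(\chi)$ with $\mathfrak T\in N$.

Let $\langle M_\gamma:\gamma<\lambda\rangle$ be a continuous chain of elementary submodels of $H(\chi'')$ of size $\mu$, containing $\mathfrak T,\chi,\chi'$, whose union includes $\lambda$. Let $E$ be the club of $\gamma$ with $M_\gamma\cap\lambda=\gamma$. For $\gamma\in E$, the plan $\mathbf p_\gamma$ has length $\gamma$. If $N$ is a model or some $M_\beta$, then 6.3(3) gives
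$$\dot C\in N,\ \gamma\notin N\quad\Longrightarrow\quad[\![\dot C\in\dot U^\gamma]\!]=[\![\dot C\in\dot U]\!].\tag{$\ddagger$}$$

**7.1 Lemma.** *Let $\gamma\in E$, let $S\in M_\gamma$ be a small subset of $\lambda$, let $N$ be a model, and let $\zeta<\lambda$. There are $\beta<\gamma$ and an isomorphism $h$ of $N$ onto a model $N'$, fixing $\mathfrak T$, such that:*

1. *$R=N\cap N'\cap\lambda$ belongs to $M_\gamma$, includes $S\cap N$, and is fixed pointwise by $h$.*
2. *$h$ maps $N\cap\beta$ into $\beta$, and $N\cap[\beta,\lambda)$ into $[\zeta,\lambda)$.*

*Proof.* Let $\kappa=|N|$. In $M_\gamma$, choose a small $P\prec H(\chi')$, closed under $\kappa$-sequences, with $S\cup\{\mathfrak T,\chi\}\subseteq P$. Then $\eta=\sup(P\cap\lambda)$ has cofinality greater than $\kappa$, so some $\beta\in P\cap\lambda$ lies above $N\cap\eta$. Put $R=N\cap P\cap\lambda$.

Both $R$ and the isomorphism type of $(N,\in,\mathfrak T,N\cap\beta,\xi)_{\xi\in R}$ belong to $P$. Consider the statement: for every $\zeta<\lambda$ and every $Y\in[\lambda]^{\le\kappa}$, there is a model of this type, with the same $\beta$ and $R$, which misses $[\beta,\zeta)$ and $Y\setminus R$. For $\zeta,Y\in P$, the model $N$ is a witness. By elementarity the statement is true. Apply it with $Y=N\cap\lambda$. ∎

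Apply 2.2(3) to $E$, and list the resulting set as $\beta_0<\gamma_0<\beta_1<\gamma_1<\cdots$, with supremum $\delta$. Put $L=\{\gamma_j:j<\omega_1\}$.

We now construct $\aleph_1$ *pieces*. Each is a pair $(N,f)$, where $N$ is a model and $f:L\to\lambda$. The *root pieces* have $f=\mathrm{id}$ and $N\in M_\delta$. Choose $\aleph_1$ of them so that every set of rank below $\delta$ is contained in one; this is possible by 2.2(1). Include, for each finite $F\subseteq L$, a root piece $N_F\supseteq F$ of size $\aleph_1$.

The other pieces are added in steps $e<\omega_1$. Each step handles a task $(j,n,\mathcal Q)$, where $j=j(e)<\omega_1$, $n<\omega$, and $\mathcal Q$ is a finite set of existing pieces. Bookkeeping ensures that every task is handled.

At step $e$, choose $\zeta_e\in E\setminus\delta$, above the earlier $\zeta_{e'}$, such that $N\cap\lambda\in M_{\zeta_e}$ for every existing piece. Choose a model $N^*$ which includes the models in $\mathcal Q$, all the $N_F$, and the ranges of all existing maps $f$. Apply 7.1 to $\gamma_j$, $S_{\beta_j,n}$, $N^*$ and $\zeta_e$, obtaining $h_e$ and $R_e$.

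**The set $F_e=R_e\cap L$ is finite** and lies below $\gamma_j$. This is the point of 2.2(3). For $\gamma\in L$, put $\gamma^*=\gamma$ if $\gamma\in F_e$, and $\gamma^*=\gamma_j$ otherwise. For each piece $(N,f)$ in $\mathcal Q$ or among the $N_F$, add the piece
$$(h_e[N],f'),\qquad f'(\gamma)=h_e(f(\gamma^*)).$$
Each new $f'$ has finite range, and $h_e[N]\cap\lambda\subseteq\gamma_j\cup[\zeta_e,\zeta_{e+1})$.

**7.2 Lemma.** *Let $\gamma\in L$, and let $(N_l,f_l)$ be finitely many pieces. Suppose that $b_l,\dot C_l\in N_l$, that $b_l$ forces $\dot C_l\in\dot U^{f_l(\gamma)}$, and that $\bigwedge_l b_l\ne0$. Then $\bigwedge_l(b_l\wedge[\![k\in\dot C_l]\!])\ne0$ for some $k$.*

*Proof.* This is clear for root pieces. We show that step $e$ preserves it. The idea is that a conflict between old and new pieces would be witnessed by a name from $M_{\gamma_j}$, on which the two ultrafilters concerned agree.

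Write $h=h_e$ and $j=j(e)$. Let $a$ be the meet of the $b_l$ from old pieces, and let $a_k$ be the corresponding meet of the $b_l\wedge[\![k\in\dot C_l]\!]$. For the new pieces these meets have the form $h(c)$ and $h(c_k)$, where $c$ and $c_k$ come from old pieces satisfying the hypotheses for $\gamma^*$. Suppose that $a\wedge h(c)\ne0$, but $a_k\wedge h(c_k)=0$ for all $k$.

Let $x$ be the set of $\xi\in\bigcup_k\operatorname{supp}c_k$ with $h(\xi)\in\bigcup_k\operatorname{supp}a_k$. Then $h(\operatorname{rk}x)=\operatorname{rk}h[x]<\zeta_e$. By 7.1(2), both $x$ and $h[x]$ belong to $M_{\gamma_j}$.

Define $\dot Y\in N^*$ by $[\![k\in\dot Y]\!]=(c_k)_x$, as in 3.3(d). This name is determined by the countable object $\langle T_x(c_k):k<\omega\rangle$ over $x$, so it belongs to $M_{\gamma_j}$. Likewise $h(\dot Y)\in M_{\gamma_j}$. So both names lie in a root piece, which we take to contain $\gamma$ and $\gamma^*$. By 3.3(d),
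$$c_k\le[\![k\in\dot Y]\!],\qquad a_k\wedge[\![k\in h(\dot Y)]\!]=0.$$

The induction hypothesis for $\gamma^*$, applied together with the complement of $\dot Y$, shows that $c$ forces $\dot Y\in\dot U^{\gamma^*}$. Therefore $h(c)$ forces $h(\dot Y)\in\dot U^{h(\gamma^*)}$.

If $\gamma\in F_e$, then $h(\gamma^*)=\gamma$. Otherwise $h(\gamma^*)\notin M_{\gamma_j}$ and $\gamma\notin h[N^*]$, and $(\ddagger)$ applies to both ordinals. In either case $h(c)$ forces $h(\dot Y)\in\dot U^\gamma$. So $a$ is compatible with $[\![h(\dot Y)\in\dot U^\gamma]\!]$. The induction hypothesis for $\gamma$ now gives $k$ with $a_k\wedge[\![k\in h(\dot Y)]\!]\ne0$, a contradiction. ∎

Let $\alpha^*=\sup_e\zeta_e$. Let $\mathbb D$ be the subalgebra of $\mathbb B$ generated, by finite operations only, from $\mathbb B_\delta$ and the algebras $\mathbb B\cap N$ of the pieces.

**7.3 Lemma.** *The completion of $\mathbb D$ is the algebra of a scheme of length $\alpha^*$ extending the scheme of $\mathbf p_\delta$. For every piece, $\mathbb B\cap N$ is a complete subalgebra of it, with the same terms and the same operation $\lim$ as before.*

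*Proof.* Each generating algebra is complete in $\mathbb B$, so its maximal antichains remain maximal in $\mathbb D$. Let $\mathbb D_\xi$ be generated by the intersections of these algebras with $\mathbb B_\xi$, and let $\mathbb B^*_\xi$ be its completion.

If $\xi\in N$, then $\rho_{\xi,s}$ preserves $N$. If $\xi\notin N$, then $\mathbb B_{\xi+1}\cap N\subseteq\mathbb B_\xi$. So $\rho_{\xi,s}$ maps $\mathbb D_{\xi+1}$ onto $\mathbb D_\xi$. For nonzero $d\in\mathbb D_{\xi+1}$, some $\rho_{\xi,s}d$ is nonzero, and every nonzero element of $\mathbb D_\xi$ below it is compatible with $d$. At a limit the earlier algebras are dense, since the factors of a finite meet can be shrunk one at a time. By induction, each $\mathbb D_\xi$ is a regular subalgebra of the later ones.

Extend each $\rho_{\xi,s}$ to the completions. It remains a retraction, being the identity on a dense subalgebra of its target. Requirement 3.1(2) holds for elements of the generating algebras, hence for their finite meets, hence for all elements. Steps above $\delta$ whose index lies in no piece are taken to be trivial.

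Let $\eta>\delta$ have cofinality $\omega$. Keep $\rho_{\eta,n}$ on the algebra generated by $\mathbb D_{\eta_n}$ and the algebras $\mathbb B_\eta\cap N$ with $\eta\in N$, and extend it to $\mathbb B^*_\eta$. A piece not containing $\eta$ has no element first appearing at $\eta$. So the terms of elements of pieces are unchanged.

Finally, the restrictions of $\dot{\mathcal U}$ to the generating algebras have the strong finite intersection property. Indeed, a member of $\mathbb D$ forcing a bound on such an intersection would force the same bound in $\mathbb B$. Extend their union to an ultrafilter. ∎

## 8 Mathias Reals — $\operatorname{Con}(\neg\mathrm{RPC})$

**8.1 Theorem.** *There are a plan $\mathbf q\in\mathbb K$ extending all $\mathbf p_\gamma$ $(\gamma<\delta)$ and a name $\dot X$ such that each $X\cap B_{\gamma_j}$ is forced to be infinite and, for all large $j$, the plan has at level $j$ the promise*
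$$\pi_j=(\dot X,\dot B_{\gamma_j},\{\dot B_{\gamma_{j'}}:j'<j\}).$$

*Proof.* The idea is to put $X$, apart from finitely many earlier sets, inside copies of $B_{\gamma_j}$. A program then keeps $\pi_j$ by substituting a copy for the original.

*The scheme.* A *cover* is a set $K=\operatorname{ran}f$, where $(N,f)$ is a piece other than a root piece and $K\subseteq N$. For finite $K$ write $B_K=\bigcup_{\gamma\in K}B_\gamma$. Over the scheme of 7.3, let $\mathcal F$ be generated by the cofinite sets and the sets $B_K$ for covers $K$.

By 7.2, every member of $\mathcal F$ has infinite intersection with every $B_\gamma$, $\gamma\in L$. Here we use that finite meets of elements of pieces are dense in $\mathbb D$, since $\mathbf p_\delta$ is rich. Add a Mathias real $X$ for $\mathcal F$. By genericity, it also meets each of these sets infinitely. Then add trivial steps until the length is a limit and $\dot X$ is known.

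*The plan.* Put
$$I_j=[\beta_j,\delta)\cup\bigcup\{[\zeta_e,\zeta_{e+1}):j(e)\ge j\}.$$
These sets decrease and have empty intersection. Below $\alpha^*$, take the alphabets of $\mathbf p_\lambda$, and add $(j(e),h_e)$ to $a(\gamma)$ for every $e$ and every $\gamma\in I_{j(e)}$. From $\alpha^*$ on, let the alphabets be empty.

Choose $i'\ge i$ such that $\dot X$ is $i'$-low. Below $i'$ make no promises. For $j\ge i'$, let $\Pi_j$ consist of $\pi_j$ and the level $j$ promises of $\mathbf p_{\beta_j}$, which we call *old*. No pair of level $j$ or more was added below $\beta_j$, so all names in these promises are as low as required. Once $(*)_j$ is verified, $\mathbf q$ is a plan extending every $\mathbf p_\gamma$, $\gamma<\delta$.

Fix $j\ge i'$, finitely many sets $Z$, and finitely many old promises. Fix also a condition $c=b\wedge[s,\dot C]$, where $b$ is a finite meet of elements $b_l$ of pieces and $\dot C$ is a finite intersection of sets $B_K$ for covers $K$. Such conditions are dense. We need a program $w$ which respects the sets $Z$, and a nonzero element below $c\wedge c^w$ which forces that $w$ keeps $\pi_j$ and the given old promises.

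*Substituting a copy.* Let $\mathcal Q$ consist of the pieces supplying the $b_l$ and the $K$, and a root piece containing $\gamma_j$ and the middle names of the given old promises. Call a piece *lower* if it was added at a step $e$ with $j(e)<j$, and *upper* otherwise. Since $\Gamma(N\cap\lambda)\subseteq N$ for any model,
$$\Gamma(N\cap\lambda)\subseteq\beta_j\cup I_j\ \text{ for upper }N,\qquad \Gamma(N\cap\lambda)\cap I_j=\emptyset\ \text{ for lower }N.$$

Let $z$ be the union of the supports of $\dot B_{\gamma_j}$, of the $b_l$ from upper pieces, and of the $\dot B_\gamma$ for $\gamma$ in the covers from upper pieces. Every subset of $z$ has rank in $\beta_j\cup I_j$. For lower $N$, it follows that $\operatorname{rk}(z\cap N)<\beta_j$. So we can choose $n$ such that $S_{\beta_j,n}$ includes:

- $z\cap N$ for each lower piece in $\mathcal Q$;
- each $z\cap Z$ whose rank is below $\beta_j$;
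- the supports of the given old middle names.

Let step $e$ handle $(j,n,\mathcal Q)$, and write $h=h_e$. Let $v$ agree with $h$ on $z$ and be the identity elsewhere. By 7.1(1), $v$ is the identity on $S_{\beta_j,n}$. If $v$ moves a point of $Z$, then $\operatorname{rk}(z\cap Z)\in I_j$, and so $h\in a_j(Z)$. Thus $v$ respects each $Z$ at level $j$.

The valuation $v$ fixes the old middle names and everything from the lower pieces of $\mathcal Q$. On the objects used to define $z$ it acts as $h$, because it relabels their terms by $h$. In particular $b^v\ge b\wedge h(b)$.

The set $x=\operatorname{supp}b\cap\operatorname{supp}h(b)$ is fixed pointwise by $h$, so $T_x(b)=T_x(h(b))$. By 3.3(d), $b\wedge h(b)\ne0$. Hence $b'=b\wedge b^v$ is nonzero.

*Keeping the old promises.* Let $\mathcal Q'$ consist of the pieces in $\mathcal Q$ and their copies at step $e$. Apply $(*)_j$ in $\mathbf p_\lambda$, to a generic filter on $\mathbb B$ containing $b'$ and to the given old promises. Ask that the program $u$ respect $N\cap\lambda$ and each $Z\cap N$, for all $N$ in $\mathcal Q'$. Ask also that it respect the supports of $\dot B_{h(\gamma_j)}$ and of the finitely many $\dot B_\gamma$ occurring in $\dot C^v$. These names are $i$-low in $\mathbf p_\lambda$, so $u$ fixes them.

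Each $N\cap\lambda$ is closed, so $u$ maps each piece of $\mathcal Q'$ into itself. Thus $b'^u\in\mathbb D$, and the inclusions by which $u$ keeps the old promises have Boolean values in $\mathbb B_\delta$. So some nonzero $d\in\mathbb D$ below $b'\wedge b'^u$ forces these inclusions.

Reset the valuations in $u$ to the identity outside the pieces of $\mathcal Q'$, and replace each ordinal $\beta>\alpha^*$ occurring in a triple of $u$ by $\alpha^*$. By 3.3(b) and 7.3, we obtain a program of the new scheme with the same action on these pieces. It respects each $Z$, since the pairs it uses come from the sets $\Gamma(Z\cap N)\subseteq\alpha^*$.

*Passing through the Mathias real.* If $K$ comes from an upper piece, then $h[K]$ includes the cover given by the copy of that piece. So $C^{vu}=C^v$ belongs to $\mathcal F$. Also $d\le b\wedge b^{vu}$. By 3.4, the program $w=\widehat{vu}$ satisfies $d\wedge c\wedge c^w\ne0$, and $d$ forces that $w$ keeps the given old promises.

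Finally, the copy of $N_{F_e\cup\{\gamma_j\}}$ gives the cover $F_e\cup\{h(\gamma_j)\}$. Therefore
$$X\subseteq^*B_{F_e}\cup B_{h(\gamma_j)}=B_{F_e}\cup B_{\gamma_j}^w .$$
Since $F_e$ is a finite subset of $\{\gamma_{j'}:j'<j\}$, the program $w$ keeps $\pi_j$. ∎

**8.2 Proof of Theorem 1.2.** The plan $\mathbf q$ extends the arbitrary condition fixed in §5. By 8.1 and 4.4, it forces that each $X\cap B_{\gamma_j}$ is infinite and that every infinite subset of $X$ meets one of these sets infinitely. By 6.3(1), the sets $D_{\gamma_j}\supseteq B_{\gamma_j}$ belong to $\mathcal D$ and lie in distinct members of $\mathcal A$. So their traces form a MAD family on $X$. ∎

**8.3 Corollary.** *In the final model, let $\mathcal A$ be a MAD family contained in an $F_\sigma$ ideal. Then the nowhere dense set $P=\omega^*\setminus\bigcup_{A\in\mathcal A}A^*$ is not a 2-set. Consequently $\mathcal A$ has no almost disjoint refinement, and is not completely separable.*

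*Proof.* A set $Y$ is $\mathcal A$-positive exactly when $Y^*$ meets $P$. Suppose that $O_0,O_1$ are disjoint open sets, each with $P$ in its closure. Let $\mathcal D$ consist of the infinite subsets $D$ of members of $\mathcal A$ with $D^*\subseteq O_0$. Every positive set contains one, so 1.2 applies. The resulting $X$ is positive, and $O_0\cap X^*$ is dense in $X^*$. Thus $X^*$ meets $P$ and misses $O_1$, a contradiction.

If there were an almost disjoint refinement, splitting each of its members into two infinite halves would give such $O_0$ and $O_1$. ∎

**8.4 Corollary.** *Relative to the hypothesis of 1.2, RPC is independent of ZFC. So is the statement that every nowhere dense subset of $\omega^*$ is a nowhere dense subset of another nowhere dense set.*

*Proof.* The branches and antichains of ${}^{<\omega}\omega$ generate an $F_\sigma$ ideal. By Ramsey's theorem, the branches together with a maximal almost disjoint family of antichains form a MAD family in it. So RPC fails in the final model, while it holds under CH. The two statements are equivalent by Simon [Si1]. ∎

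**8.5 Corollary.** *In the final model every maximal almost disjoint family $\mathcal O$ of antichains of ${}^{<\omega}\omega$ has size $\mathfrak c=\aleph_{\omega+1}$, but some $\aleph_1$ of its members already form a MAD family on some set of nodes.*

*Proof.* A smaller family appears at a bounded stage, and a later Cohen real destroys its maximality [Le, §5]. A set of nodes with no infinite antichain is a finite union of chains. So 1.2 applies to the ideal in 8.4, with $\mathcal A=\mathcal D=\mathcal O$. ∎

## 9 Open Questions

The problem of Erdős and Shelah is settled here only for families inside an $F_\sigma$ ideal. The ideal is what keeps the ultrafilter of §6 disjoint from $\mathcal A$.

**9.1 Question.** Is it consistent that there is no completely separable MAD family at all?

Leathrum [Le, §7] uses CH to build a maximal family of antichains which survives Sacks forcing.

**9.2 Question.** Can a failure of approachability also give a model in which Sacks forcing destroys every MAD family?

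**9.3 Question.** What is the exact consistency strength of the failure of RPC?

## References

[BS] B. Balcar and P. Simon, *Disjoint refinement*, Handbook of Boolean Algebras, vol. 2, North-Holland, 1989.

[BlS] A. Blass and S. Shelah, *Ultrafilters with small generating sets*, Israel J. Math. 65 (1989).

[Br] J. Brendle, *Mob families and mad families*, Arch. Math. Logic 37 (1998).

[ES] P. Erdős and S. Shelah, *Separability properties of almost-disjoint families of sets*, Israel J. Math. 12 (1972).

[HJS] A. Hajnal, I. Juhász and S. Shelah, *Splitting strongly almost disjoint families*, Trans. Amer. Math. Soc. 295 (1986).

[He] S. H. Hechler, *Generalizations of almost disjointness, c-sets, and the Baire number of βN − N*, General Topology Appl. 8 (1978).

[HS] M. Hrušák and P. Simon, *Completely separable MAD families*, Open Problems in Topology II, Elsevier, 2007.

[JL] H. Jakob and M. Levine, *Failure of approachability at the successor of the first singular for any cofinality*, arXiv:2503.18898.

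[Le] T. E. Leathrum, *A special class of almost disjoint families*, arXiv:math/9403201.

[MRS] H. Mildenberger, D. Raghavan and J. Steprāns, *Splitting families and complete separability*, Canad. Math. Bull. 57 (2014).

[PG] J. de J. Pelayo Gómez, *$\mathfrak d=\omega_1$ implies $\mathfrak a=\omega_1$*, arXiv:2610.00639.

[Sh1] S. Shelah, *Two cardinal invariants of the continuum ($\mathfrak d<\mathfrak a$) and FS linearly ordered iterated forcing*, Acta Math. 192 (2004).

[Sh2] S. Shelah, *MAD saturated families and SANE player*, Canad. J. Math. 63 (2011).

[Si1] P. Simon, *A note on nowhere dense sets in $\omega^*$*, Comment. Math. Univ. Carolin. 31 (1990).

[Si2] P. Simon, *A note on almost disjoint refinement*, Acta Univ. Carolin. Math. Phys. 37 (1996).
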